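\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\dist}{dist}

\title{Exponential Multiplicity of Jammed Packings and Energy Minima}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Stillinger's conjecture predicts that $N$ identical particles have only exponentially many
stable configurations, up to relabeling. We prove this upper bound in every dimension for
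jammed packings of hard spheres, for rigid clusters of sticky spheres, and for finite-range
semi-algebraic potentials at fixed density and bounded energy per particle. Jamming is treated
as a failure of constraint qualification along a diagonal perturbation, and the Milnor--Thom
theorem is applied only to the active sets that a packing can realize. Examples show that
exponential growth does occur. For untruncated Lennard-Jones clusters, we obtain an exponential
bound on the number of minima protected by a barrier of any fixed height.
\end{abstract}

\maketitle

\section{Introduction}

A liquid that is quenched, or a box of grains that is compressed, comes to rest in one of a
very large number of stable configurations. Stillinger and Weber \cite{SW82} based a theory of
liquids and glasses on these \emph{inherent structures}. The theory presupposes that their
number, for $N$ identical particles, behaves like $N!\,e^{cN}$. The same growth is needed for
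the entropy of a granular material to be extensive \cite{APF14}, and it underlies the study of
energy landscapes \cite{Wal03} and of jammed packings \cite{TS10}.

Exponentially many stable configurations are easy to produce, for instance by placing
vacancies in a crystal. The difficulty is the upper bound. Stillinger \cite{Sti99} supported
it by a physical argument, and we refer to it as \emph{Stillinger's conjecture}. Numerical
evidence is mixed. The number of known critical configurations of hard spheres seems to grow
exponentially \cite{EGM21}. On the other hand, the number of rigid clusters of sticky spheres,
enumerated in \cite{AMB11} and then by Holmes-Cerfon \cite{HC16}, grows roughly like $(N-5)!$
over the computed range.

To our knowledge, the only rigorous upper bounds for these models in dimension $d\ge2$ come
from general real algebraic geometry. Since $N$ balls in $\R^d$ obey about $N^2/2$ quadratic
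constraints in $dN$ variables, the estimates of \cite{BPR05} allow $(KN)^{dN}$ labeled
configurations. This exceeds the conjectured value by a factor of order $N^{(d-1)N}$. The
expected order $N!\,K^N$ is known for the Betti numbers of axis-parallel hard squares at fixed
density, where a cubical model is available \cite{AKM24}. We address two questions:

\smallskip
\begin{itemize}
\item[--] \emph{Is the number of jammed packings, or of rigid clusters, of $N$ equal balls at
most exponential in $N$?}
\item[--] \emph{Does the same hold for the minima of a pair potential?}
\end{itemize}
\smallskip

Our starting point is the work of Bolte, Hochart and Pauwels \cite{BHP18} on the sets
$[g_1\le\alpha,\dots,g_m\le\alpha]$. They proved that, for definable data, constraint
qualification fails for finitely many $\alpha$ only. For polynomial data they counted these
values, by attaching to each of them a whole connected component of an algebraic set. Inflating
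a packing is a diagonal perturbation of this kind, and a jammed packing is a point where
qualification fails. The bound of \cite{BHP18} is exponential in the number of constraints,
hence in $N^2$. However, their argument needs only those sets of constraints that can be active
together. For packings, such sets have size $O(N)$ and there are exponentially many of them up
to relabeling.

Section~\ref{sec:hard} answers the first question. In a polytope, $N$ equal balls have at most
$K^N$ jammed states, \emph{all densities taken together} (Theorem~\ref{thm:main} and
Corollary~\ref{cor:jam}). For labeled balls with arbitrary radii the bound is $N!\,K^N$, where
$K$ does not depend on the radii. The same bound holds for the total Betti number of the
configuration space (Theorem~\ref{thm:betti}). The number of rigid clusters is also at most
$K^N$ (Theorem~\ref{thm:rigid}), so the factorial growth seen in the enumerations cannot
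persist.

Section~\ref{sec:soft} deals with the second question. For semi-algebraic potentials of finite
range, which include the harmonic, Hertzian and truncated Lennard-Jones models, we bound the
number of all critical configurations of bounded energy per particle (Theorem~\ref{thm:soft}).
For merely smooth potentials such a statement is false, and one has to discard shallow minima.
By a separate argument, we show that a Lennard-Jones cluster, with no truncation, has at most
$(K/\delta)^{3N}$ wells of depth $\delta$ (Corollary~\ref{cor:LJ}).

Two points are not settled here. We do not bound the number of arbitrarily shallow minima for
potentials of infinite range, and we do not prove that the exponential rates converge as
$N\to\infty$. Our constants are large and we have not tried to optimize them.

\section{Packings as perturbed constraint sets}

\subsection{Notation and definitions}

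Throughout, $d\ge2$. The letter $K$ denotes positive constants, which may change from line to
line and never depend on $N$. The classical results that we use are stated in
Appendix~\ref{sec:app}.

The container is a compact polytope
$\Omega=\{y\in\R^d\mid \ell_1(y)\ge0,\dots,\ell_f(y)\ge0\}$, where the $\ell_k$ are affine
functions with unit gradients. Fix $\rho_1,\dots,\rho_N>0$. For $x\in(\R^d)^N$ and
$\alpha\in\R$, consider the polynomials
\[
 \|x_i-x_j\|^2-\alpha^2(\rho_i+\rho_j)^2\quad(i<j),\qquad
 \ell_k(x_i)-\alpha\rho_i\quad(i\le N,\ k\le f).
\]
We denote them by $h_e(x,\alpha)$, where $e$ ranges over the pairs of balls and the ball--wall
pairs. Their gradients $\nabla h_e(x)$ with respect to $x$ do not depend on $\alpha$. For a
\emph{scale} $\alpha>0$, the set
\[
 C_\alpha=\{x\mid h_e(x,\alpha)\ge0\text{ for all }e\}
\]
is the configuration space of balls of radii $\alpha\rho_1,\dots,\alpha\rho_N$ in $\Omega$. The
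\emph{active set} of $x\in C_\alpha$ is $L(x,\alpha)=\{e\mid h_e(x,\alpha)=0\}$.

\begin{definition}[Singular packings, jammed states]
A point $x\in C_\alpha$ is \emph{singular} if
\[
 0\in\co\{\nabla h_e(x)\mid e\in L(x,\alpha)\}.
\]
In that case $\alpha$ is called a \emph{singular scale}. We denote by $Z$ the set of pairs
$(x,\alpha)$ such that $\alpha>0$ and $x\in C_\alpha$ is singular. A \emph{jammed state} is a
connected component of some $C_\alpha$ that meets no $C_\beta$ with $\beta>\alpha$.
\end{definition}

A point is singular exactly when the Mangasarian--Fromovitz constraint qualification (MFCQ)
fails there. In mechanical terms, its contacts carry a nonzero compressive stress in
equilibrium. These are the balanced configurations of Baryshnikov, Bubenik and Kahle
\cite{BBK14}. Jammed states include the packings that are isolated in $C_\alpha$. They also
allow for loose balls rattling in a cage.

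Let $\Gamma$ be the group of permutations of $\{1,\dots,N\}$ that preserve the radii, and let
$M=N!/|\Gamma|$. Thus $M=1$ for equal balls, and $M\le s^N$ for a mixture of $s$ species.

\subsection{Finiteness of singular scales}

\begin{lemma}\label{lem:finite}
There are finitely many singular scales. Each connected component of $Z$ is compact and lies
over a single scale. If $J\subset C_\alpha$ is a jammed state, then $J\times\{\alpha\}$ is a
connected component of $Z$.
\end{lemma}

\begin{proof}
Denote by $g_e$ the $\mathcal C^1$ semi-algebraic functions
\[
 -\|x_i-x_j\|^2/(\rho_i+\rho_j)^2\quad\text{and}\quad-\ell_k(x_i)\,|\ell_k(x_i)|/\rho_i^2 .
\]
Then $C_\alpha=[g_e\le-\alpha^2\text{ for all }e]$, and $\nabla g_e$ is a negative multiple of
$\nabla h_e$ whenever $e$ is active. The first claim follows from Fact~\ref{fact:bhp}(i). The
singular points of a given $C_\alpha$ form a compact set, which gives the second claim.

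Suppose that $x\in J$ is not singular. By separation, there is $y$ with
$\langle\nabla h_e(x),y\rangle>0$ for all active $e$. For small $t>0$, the point $x+ty$
satisfies all constraints strictly. It then belongs to $J$ and to some $C_\beta$ with
$\beta>\alpha$, a contradiction. Hence $J\times\{\alpha\}\subset Z$. The component of $Z$
containing this set lies in $C_\alpha\times\{\alpha\}$, so it equals $J\times\{\alpha\}$.
\end{proof}

\subsection{Realizable active sets}

The \emph{contact graph} of a family of balls with disjoint interiors joins two balls when they
touch. It is known that graphs with small separators can be described with a linear number of
bits \cite{BBKa03,DN10}. We include the proof in the case we need.

\begin{lemma}\label{lem:graphs}
The contact graphs of $n$ balls in $\R^d$, with arbitrary radii, have at most $3^dn$ edges.
They fall into at most $K^n$ isomorphism classes, where $K=K(d)$.
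\end{lemma}

\begin{proof}
Let $B$ be a smallest ball. Every ball touching $B$ contains a ball congruent to $B$ that
touches $B$. Comparing volumes, $B$ has at most $3^d$ neighbors. Deleting $B$ and repeating
gives the first claim.

Let $t(n)$ be the number of classes. Take $\theta$ from Fact~\ref{fact:sep}, and set
$\theta'=(1+\theta)/2$ and $\gamma=1-1/(2d)$. For large $n$, a contact graph is the union of
two induced subgraphs that share $s\le Kn^{1-1/d}$ vertices. These are contact graphs, and
their orders satisfy
\[
 n_1+n_2=n+s,\qquad(1-\theta')n\le n_1,n_2\le\theta'n .
\]
The class of the union is determined by the two classes and by an ordered list of the shared
vertices in each. This leaves at most $n^{2+2s}$ choices besides the two classes. Hence there
is $n_0$ such that, for $n\ge n_0$, we have $s\le n^\gamma$ and
\[
 \log t(n)\le\max_{n_1,n_2}\big(\log t(n_1)+\log t(n_2)\big)+n^\gamma .
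\]
Put $1+\eta=(\theta')^{\gamma-1}>1$ and $b=2/\eta$. Since
$n_i^\gamma\ge n_i(\theta'n)^{\gamma-1}$, we have $n_1^\gamma+n_2^\gamma\ge(1+\eta)n^\gamma$.
Enlarge $n_0$ so that $n-bn^\gamma\ge1$ for $n\ge(1-\theta')n_0$. Then choose $a\ge1$ such that
$\log t(n)\le a(n-bn^\gamma)$ for $(1-\theta')n_0\le n\le n_0$. This inequality extends to all
$n>n_0$ by induction, because
\[
 a\big(n+s-b(1+\eta)n^\gamma\big)+n^\gamma
 =a(n-bn^\gamma)+as-(2a-1)n^\gamma\le a(n-bn^\gamma).\qedhere
\]
\end{proof}

Let $\cL=\{L(x,\alpha)\mid\alpha>0,\ x\in C_\alpha\}$ be the family of \emph{realizable} active
sets.

\begin{corollary}\label{cor:active}
Every $L\in\cL$ has at most $(3^d+f)N$ elements. The family $\cL$ has at most $N!\,K^N$ members
and at most $MK^N$ orbits under $\Gamma$, where $K=K(d,f)$.
\end{corollary}

\begin{proof}
An active set consists of a contact graph and, for each ball, a set of walls. So $\cL$ meets at
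most $t(N)2^{fN}$ orbits of the full symmetric group. Each of these has at most $N!$ elements
and splits into at most $M$ orbits of $\Gamma$.
\end{proof}

\section{Exponential bounds for hard spheres}\label{sec:hard}

\subsection{A bound on the number of jammed states}

The next proof adapts that of \cite[Th.~3.10]{BHP18}, from which we take the choice of a
maximal active set. We count components rather than values, and we sum over $\cL$ only.

\begin{theorem}[Singular packings]\label{thm:main}
There is $K=K(d,f)$ such that, for all $N$ and all radii, the connected components of $Z$ form
at most $MK^N$ orbits under $\Gamma$.
\end{theorem}

\begin{proof}
For $L\in\cL$, let $V_L$ be the set of solutions $(x,w,\beta)\in\R^{dN}\times\R^L\times\R$ of
\begin{equation}\label{eq:system}
 h_e(x,\beta)=0\quad(e\in L),\qquad
 \sum_{e\in L}w_e^2\,\nabla h_e(x)=0,\qquad\sum_{e\in L}w_e^2=1 .
\end{equation}
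These equations have degree at most $3$. By Fact~\ref{fact:MT}(i), the set $V_L$ has at most
$3\cdot5^{dN+|L|}$ connected components.

Let $\Sigma$ be a component of $Z$. Choose $(\bar x,\alpha)\in\Sigma$ whose active set $L$ has
the largest possible cardinality. Since $\bar x$ is singular, there is $\bar w$ with
$(\bar x,\bar w,\alpha)\in V_L$. Let $Q$ be the component of $V_L$ containing this point, and set
\[
 T=\{(x,w,\beta)\in Q\mid(x,\beta)\in\Sigma\}.
\]
We claim that $T=Q$. The set $T$ is nonempty, and it is closed since $\Sigma$ is compact by
Lemma~\ref{lem:finite}. To see that it is open in $Q$, take $(x,w,\beta)\in T$. The active set
of $(x,\beta)$ contains $L$, hence equals $L$ by maximality. Thus $\beta>0$ and
$h_e(x,\beta)>0$ for all $e\notin L$. These strict inequalities persist at every nearby point
$(x',w',\beta')$ of $Q$. Together with \eqref{eq:system}, they say that $x'$ is a singular
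point of $C_{\beta'}$, that is, $(x',\beta')\in Z$. The semi-algebraic set $Z$ has finitely
many components, so $\Sigma$ is open in $Z$. Therefore $(x',\beta')\in\Sigma$ when this point is
close enough to $(x,\beta)$. This proves the claim.

The projection of $Q$ thus lies in $\Sigma$, so the pair $(L,Q)$ determines $\Sigma$. Fix one
representative in each $\Gamma$-orbit of $\cL$. After applying an element of $\Gamma$ to
$\Sigma$, we may assume that $L$ is one of them. By Corollary~\ref{cor:active}, the number of
orbits of components is at most
\[
 MK^N\cdot3\cdot5^{(d+3^d+f)N}.\qedhere
\]
\end{proof}

Combining the theorem with Lemma~\ref{lem:finite}, we obtain the conjectured bound.

\begin{corollary}[Stillinger's bound for hard spheres]\label{cor:jam}
The number of singular scales is at most $MK^N$. So is the number of jammed states, summed over
all scales and counted up to permutations of equal balls. In particular, both numbers are at
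most $K^N$ for equal balls, and there are at most $N!\,K^N$ labeled jammed states for any radii.
\end{corollary}

The following example, for which $M\le2^N$, shows that an exponential bound is the best one can
expect in any dimension.

\begin{example}
Let $\Omega=[0,2q]^d$ with $q$ a large integer. Place $q^d$ unit balls at the points with odd
integer coordinates. Call \emph{site} a point of $2d\,\Z^d$ at distance at least $d$ from the
boundary. There are $m\ge q^d/K$ sites. At any $\lfloor m/2\rfloor$ of them, insert a ball of
radius $\sqrt d-1$. Each inserted ball touches $2^d$ unit balls, and we get a point $x\in C_1$.

If $x$ were not isolated in $C_1$, there would be $v\ne0$ with
$\langle\nabla h_e(x),v\rangle\ge0$ for all active $e$. Consider a row of unit balls between
two opposite walls. The component of $v$ along the row is nonnegative at the first ball,
nondecreasing, and nonpositive at the last ball. Hence $v$ vanishes on the unit balls. At an
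inserted ball we then have $\langle v_i,\sigma\rangle\ge0$ for all $\sigma\in\{\pm1\}^d$, so
$v_i=0$ too. Thus $\{x\}$ is a jammed state. We obtain $\binom m{\lfloor m/2\rfloor}$ states
that are distinct up to relabeling, with $N=q^d+\lfloor m/2\rfloor$ balls.
\end{example}

\subsection{Topology of the configuration space}

Realizable active sets also control the topology of $C_\alpha$, including at singular scales.
We pass to a regular constraint set by a small positive perturbation.

\begin{theorem}\label{thm:betti}
For every $\alpha>0$, the sum of the Betti numbers of $C_\alpha$, over any field, is at most
$N!\,K^N$ with $K=K(d,f)$.
\end{theorem}

\begin{proof}
Assume $C_\alpha\neq\emptyset$ and set $n=dN$. For a vector $\mu$ with positive entries, let
\[
 D_\mu=\{x\mid h_e(x,\alpha)\ge-\mu_e\text{ for all }e\}.
\]
This set is compact. By compactness, if $\mu$ is small then every active set of $D_\mu$ is
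contained in a member of $\cL$. By Fact~\ref{fact:bhp}(ii) and Fubini's theorem, there is a
positive vector $v$ such that, for almost all $t>0$, the active gradients are linearly
independent throughout $D_{tv}$. For $t\le1$, the sets $D_{tv}$ are the sublevel sets in $D_v$
of the function $\max\{0,\max_e(-h_e/v_e)\}$, whose zero set is $C_\alpha$. By
Fact~\ref{fact:retract}, they are homotopy equivalent to $C_\alpha$ for small $t$. Fix
$\mu=tv$ with these three properties.

For a set $L$ of constraints, let $Y_L$ be the set of $(x,\lambda)\in\R^n\times\R^L$ such that
$h_e(x,\alpha)=-\mu_e$ for $e\in L$ and the gradients $\nabla h_e(x)$, $e\in L$, are
independent. It is a manifold of dimension $n$, possibly empty. Define
\[
 \pi_L:Y_L\to\R^n,\qquad\pi_L(x,\lambda)=\sum_{e\in L}\lambda_e\nabla h_e(x).
\]
By Sard's theorem, we can choose $c\ne0$ that is a regular value of every $\pi_L$ and is not
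the image of any point having a zero multiplier $\lambda_e$. The differential of $\pi_L$ is
onto exactly when $\sum_e\lambda_e\nabla^2h_e$ is nondegenerate on the common tangent space of
the constraints in $L$. So all KKT points of $\langle c,\cdot\rangle$ on $D_\mu$ are
nondegenerate. By Fact~\ref{fact:morse}, their number bounds the sum of the Betti numbers.

A KKT point with active set $L$ gives an isolated solution of the quadratic system
\[
 h_e(x,\alpha)=-\mu_e\quad(e\in L),\qquad\sum_{e\in L}\lambda_e\nabla h_e(x)=c .
\]
By Fact~\ref{fact:MT}(i), there are at most $2\cdot3^{n+|L|}$ such solutions. We conclude by
summing over the subsets $L$ of members of $\cL$ and using Corollary~\ref{cor:active}.
\end{proof}

\subsection{Rigid clusters}

We now remove the container. Consider $N$ balls of diameter $1$ in $\R^d$ with disjoint
interiors, with centers $x$ and contact graph $G$. Set
\[
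 V_G=\{y\in(\R^d)^N\mid\|y_i-y_j\|^2=1\text{ for }ij\in G\}.
\]
As in \cite{HC16}, the cluster is \emph{rigid} if every point of $V_G$ near $x$ is congruent to
$x$. No infinitesimal rigidity is required. Let $R_d(N)$ be the number of rigid clusters up to
isometry and relabeling.

\begin{theorem}\label{thm:rigid}
We have $R_d(N)\le K^N$ with $K=K(d)$. Moreover $R_3(N)\ge2^{2N/3-O(\log N)}$, so that
$\log R_3(N)=\Theta(N)$.
\end{theorem}

\begin{proof}
The congruence class of a rigid cluster is open and closed in $V_G$. By Fact~\ref{fact:MT}(i),
each graph therefore accounts for at most $2\cdot3^{dN-1}$ clusters, and
Lemma~\ref{lem:graphs} gives the upper bound.

For the lower bound we use subsets of the hexagonal close packing. Take
$m=\lceil2N/9\rceil$ consecutive layers, and an axis through the octahedral holes,
perpendicular to the layers. In each layer, keep the triangle of balls surrounding the axis.
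Two consecutive triangles form a regular octahedron, which is rigid by Cauchy's theorem, so
this tower of $3m$ balls is rigid. In each layer, the three balls obtained by reflecting a
vertex of the triangle in the opposite edge touch at least three non-collinear balls of the
tower. Adding any $N-3m$ of these $3m$ balls gives a rigid cluster. There are
$\binom{3m}{N-3m}=2^{2N/3-O(\log N)}$ choices. An isometry from one of these clusters onto
another is determined by the preimages of four fixed non-coplanar centers of the tower. Hence
each congruence class is obtained at most $N^4$ times.
\end{proof}

\section{Applications to energy landscapes}\label{sec:soft}

We now replace hard constraints by a pair potential $\varphi:(0,+\infty)\to\R$. The energy of
$N$ distinct points is
\[
 E(x)=\sum_{i<j}\varphi(r_{ij}),\qquad r_{ij}=\dist(x_i,x_j).
\]

\subsection{Semi-algebraic potentials of finite range}

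Here the particles lie in the torus $(\R/\Lambda\Z)^d$ with $\Lambda>2$.

\begin{assumption}\label{as:short}
The function $\varphi$ is $\mathcal C^1$, semi-algebraic, and vanishes on $[1,+\infty)$.
Moreover, either $\varphi\ge0$ and $\liminf_{r\to0}\varphi(r)>0$, or $r^d\varphi(r)\to+\infty$
as $r\to0$.
\end{assumption}

This covers the potentials $(1-r)_+^2$ and $(1-r)_+^{5/2}$ and, in dimension three, the usual
algebraic $\mathcal C^1$ truncations of the Lennard-Jones potential. An \emph{inherent
structure} is a connected component of a sublevel set $[E\le e]$ on which $E$ is identically
$e$. Its points are local minimizers. Since a semi-algebraic function has finitely many
critical values, $E$ is constant on each component of its critical set. It follows that every
inherent structure is such a component.

As in Theorem~\ref{thm:main}, we describe the critical set by systems of bounded degree and of
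size $O(N)$. Artin and Mazur \cite{AM65} counted periodic points in a similar way.

\begin{theorem}[Stillinger's bound for finite-range potentials]\label{thm:soft}
Let Assumption~\ref{as:short} hold, and fix $\varrho>0$ and $u\in\R$. There is $K$ such that,
whenever $N\ge\varrho\Lambda^d$, the critical set of $E$ has at most $K^N$ connected components
of energy at most $uN$, up to relabeling. In particular, there are at most $K^N$ inherent
structures of energy at most $uN$.
\end{theorem}

\begin{proof}
Divide the torus into $V=\lfloor\Lambda\rfloor^d\le N/\varrho$ equal half-open cubes, whose side
lies in $[1,2)$. Let $n_c$ be the number of particles in the cube $c$, and set
$Q=\sum_cn_c^2$. Only particles in equal or adjacent cubes interact, and there are at most
$3^dQ$ such pairs.

We first show that $E\le uN$ implies $Q\le KN$; this is Ruelle's superstability. For small $r$,
let $a(r)=\inf_{(0,r]}\varphi>0$, and let $P_r$ be the number of pairs at distance at most $r$.
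Split each cube into $J\le Kr^{-d}$ subcubes of diameter at most $r$. The Cauchy--Schwarz
inequality gives $Q\le J(2P_r+N)$. With $b=-\inf\varphi\in[0,+\infty)$, we get
\[
 E\ge a(r)P_r-3^dbQ\ge\Big(\frac{a(r)}{2J}-3^db\Big)Q-\frac{a(r)}2N .
\]
By Assumption~\ref{as:short}, the coefficient of $Q$ is positive for a suitable fixed $r$.

There are at most $2^{N+V}$ vectors $(n_c)$. For each of them with $Q\le KN$, fix one assignment
$i\mapsto c(i)$ of particles to cubes with these occupation numbers. View the cubes as subsets
of $[0,\Lambda)^d$. Consider the triples $(i,j,v)$, with $i<j$ and $v\in\Z^d$, such that the
closures of $c(i)$ and $c(j)+\Lambda v$ meet. There are at most $3^dQ$ of them. For each one,
introduce a variable $F_{ijv}\in\R^d$. Let $\psi$ be the gradient of $z\mapsto\varphi(\|z\|)$
on $\R^d\setminus\{0\}$. The critical points with the given assignment form the projection of
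the set defined by
\[
 x_i\in c(i),\qquad(x_i-x_j-\Lambda v,\,F_{ijv})\in\operatorname{graph}\psi,\qquad
 \sum_{j>i,\,v}F_{ijv}=\sum_{j<i,\,v}F_{jiv}\quad(i\le N).
\]
The graph of $\psi$ is a fixed semi-algebraic set. So this system involves $O(N)$ polynomials
of bounded degree in $O(N)$ variables. By Fact~\ref{fact:MT}(ii), its solution set has at most
$K^N$ components. After relabeling, every component of the critical set with energy at most
$uN$ contains the projection of one of these components, for one of the chosen assignments.
This gives the bound.
\end{proof}

\begin{remark}
Smoothness cannot replace semi-algebraicity. A $\mathcal C^\infty$ potential of finite range
may have infinitely many strict local minima, and then two particles already have infinitely
many inherent structures.
\end{remark}

\subsection{Smooth potentials of infinite range}

In view of this remark, we now count only the minima that are protected by a barrier. The
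particles lie in a convex set $X\subset\R^d$, possibly $\R^d$ itself.

\begin{definition}[Wells]
For $\delta>0$, let $W(x)$ be the connected component of $[E<E(x)+\delta]$ that contains $x$.
If $x$ minimizes $E$ on $W(x)$, we say that $x$ is \emph{$\delta$-deep} and that $W(x)$ is a
\emph{$\delta$-well}.
\end{definition}

\begin{assumption}\label{as:long}
The function $\varphi$ is $\mathcal C^2$, and there are constants $A>0$ and $p'\ge p>2d$ such
that $|\varphi''(r)|+|\varphi'(r)|/r\le A(r^{-p}+r^{-p'})$ for all $r>0$.
\end{assumption}

Two cubes $z+[0,1)^d$, $z\in\Z^d$, are adjacent if their closures meet. We call $x$
\emph{admissible} if the following two conditions hold:
\begin{itemize}
\item[(i)] the particles lie in a connected family of at most $AN$ such cubes, one of which
contains the origin;
\item[(ii)] $\sum_{i\ne j}r_{ij}^{1-p}\le AN$.
\end{itemize}
Condition (i) holds in a cubic box of volume proportional to $N$, and condition (ii) limits
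overlaps on average. We shall see that both are automatic for Lennard-Jones minima.

The barrier $\delta$ is a total energy, not an energy per particle. Locating every particle well
enough to resolve it would cost a factor $N^{cN}$. We avoid this by locating precisely only the
few particles that lie near large dyadic cuts. This device is inspired by nested dissection
\cite{Geo73} and by the bound of Bravyi, Poulin and Terhal on local codes \cite{BPT10}.

\begin{theorem}\label{thm:long}
Under Assumption~\ref{as:long}, there is $K=K(d,A,p,p')$ with the following property. For
$0<\delta\le1$, the admissible $\delta$-deep configurations have at most $(K/\delta)^{dN}$
distinct wells, up to relabeling.
\end{theorem}

\begin{proof}
We attach a code to each admissible configuration, and show that the code of a $\delta$-deep
configuration determines its well. Set $q=p'+1$ and fix $\gamma\in(0,1)$ with
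$(1-\gamma)(p-d)>d$. Let $0<\eps\le1/(4\sqrt d)$ be a parameter, to be chosen at the end.

\smallskip\noindent\emph{Step 1: the coarse pattern.}
Let $z_i\in\Z^d$ be such that $x_i\in z_i+[0,1)^d$. A graph of bounded degree has at most $K^n$
connected subsets of size at most $n$ through a given vertex. By (i), there are therefore at
most $K^N$ possible multisets $\{z_1,\dots,z_N\}$. Fix one, and choose $k_*$ such that its
diameter is less than $2^{k_*}$.

Given $\tau\in\{0,\dots,2^{k_*}-1\}^d$ and $0\le k\le k_*$, the \emph{blocks of level $k$} are
the sets $\tau+2^kw+\{0,\dots,2^k-1\}^d$ with $w\in\Z^d$. A lattice point is
\emph{$k$-exposed} if some lattice point within distance $2^{(1-\gamma)k}$ of it lies in another
block of level $k$. Every point is $0$-exposed. Let $k_i$ be the largest $k$ for which $z_i$ is
$k$-exposed. For a uniformly random $\tau$, a given point is $k$-exposed with probability at
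most $2d\,2^{-\gamma k}$. So we can fix $\tau$, depending only on the multiset, such that
\begin{equation}\label{eq:levels}
 \sum_ik_i\le KN .
\end{equation}
Relabel the particles so that those of each block have consecutive indices, using an order of
the $z_i$ that depends only on the multiset. Each initial segment $\{1,\dots,m\}$ then consists
of the particles of at most $2^d$ blocks of each level, together with some particles from one
further block of level $0$.

\smallskip\noindent\emph{Step 2: the code.}
Set $w_i=1+\sum_{j\ne i}r_{ij}^{1-p}$ and $t_i=\lceil\log_2w_i\rceil$. By (ii) and Jensen's
inequality, $\sum_it_i\le KN$. Hence the vector $(t_i)$ takes at most $K^N$ values. Put
\[
 \eps_i=\eps\,2^{-q(t_i+k_i)},
\]
and divide $z_i+[0,1)^d$ into at most $(2/\eps_i)^d$ equal subcubes of side at most $\eps_i$.
The \emph{code} of $x$ consists of the multiset, the vector $(t_i)$, and the subcube containing
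each $x_i$. By \eqref{eq:levels}, there are at most $(K/\eps)^{dN}$ codes.

The definition of $w_i$ gives
\begin{equation}\label{eq:w}
 r_{ij}\ge\frac1{w_i},\qquad\sum_{j\ne i}\big(r_{ij}^{1-p}+r_{ij}^{-p'}\big)\le2w_i^{p'},\qquad
 \sum_{i\,:\,z_i=z}\frac1{w_i}\le K\quad(z\in\Z^d).
\end{equation}
The last inequality holds because $w_i\ge n/K$ when the cube of $x_i$ contains $n$ particles.
Distinguishing whether or not $\|z_i-z_j\|\ge2\sqrt d$, we also get
\begin{equation}\label{eq:decay}
 r_{ij}^{-p}+r_{ij}^{-p'}\le Kw_i^{p'}(1+\|z_i-z_j\|)^{-p}.
\end{equation}

\smallskip\noindent\emph{Step 3: exchanging particles.}
Let $x$ and $x'$ have the same code; the quantities $r_{ij}$ and $w_i$ refer to $x$. By
\eqref{eq:w}, $\|x_i-x_i'\|\le\sqrt d\,\eps_i\le r_{ij}/4$ for all $j\ne i$. So the distance
between a point of the segment $[x_i,x_i']$ and a point of $[x_j,x_j']$ lies between $r_{ij}/2$
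and $2r_{ij}$. For $0\le m\le N$, define
\[
 y^m=(x_1',\dots,x_m',x_{m+1},\dots,x_N),\qquad
 \tilde y^m=(x_1,\dots,x_m,x_{m+1}',\dots,x_N').
\]
Only the particle $i=m+1$ moves along the segment $[y^m,y^{m+1}]$, and likewise along
$[\tilde y^m,\tilde y^{m+1}]$. Since $|\varphi'(r)|\le2A(r^{1-p}+r^{-p'})$, it follows from
\eqref{eq:w} that
\begin{equation}\label{eq:step}
 E\text{ varies by at most }K\eps_iw_i^{p'}\le K_1\eps\text{ on each of these segments.}
\end{equation}
We claim that, for all $m$,
\begin{equation}\label{eq:cross}
 E(y^m)+E(\tilde y^m)-E(x)-E(x')\le K_2\eps^2 .
\end{equation}
On the left-hand side, all pairs cancel except those with $i\le m<j$. Writing
$\Phi=\varphi(\|\cdot\|)$, such a pair contributes the mixed difference
\[
 \Phi(x_i'-x_j)+\Phi(x_i-x_j')-\Phi(x_i-x_j)-\Phi(x_i'-x_j').
\]
By Assumption~\ref{as:long} and \eqref{eq:decay}, its absolute value is at most
\[
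 K\eps_i\eps_j\big(r_{ij}^{-p}+r_{ij}^{-p'}\big)
 \le K\eps^2\,\frac{2^{-qk_i}}{w_iw_j}\,(1+\|z_i-z_j\|)^{-p}.
\]
Let $B$ be a block of level $k$. We sum this bound over $z_i\in B$ and $z_j\notin B$, using the
last inequality of \eqref{eq:w} to turn sums over particles into sums over lattice points.
\begin{itemize}
\item[--] If $\|z_i-z_j\|\le2^{(1-\gamma)k}$, then $k_i\ge k$. These pairs contribute at most
$K\eps^22^{(d-q)k}$.
\item[--] The remaining pairs contribute at most $K\eps^22^{dk}2^{-(1-\gamma)(p-d)k}$.
\end{itemize}
Both bounds decay geometrically in $k$. Moreover, the pairs whose first particle lies in a given
block of level $0$ contribute at most $K\eps^2$. Summing over the decomposition of
$\{1,\dots,m\}$ found in Step~1 proves \eqref{eq:cross}.

\smallskip\noindent\emph{Step 4: conclusion.}
Take $\eps=\delta/K$ with $K$ so large that $K_1\eps+K_2\eps^2<\delta$. Assume that $x$ and
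$x'$ are both $\delta$-deep. We show by induction that $y^m\in W(x)$ and
$\tilde y^m\in W(x')$. This is clear for $m=0$. If it holds for $m$, then $E(y^m)-E(x)$ and
$E(\tilde y^m)-E(x')$ are both nonnegative. By \eqref{eq:cross}, each is at most $K_2\eps^2$.
By \eqref{eq:step}, the energy stays below $E(x)+\delta$ on $[y^m,y^{m+1}]$, and below
$E(x')+\delta$ on $[\tilde y^m,\tilde y^{m+1}]$. This completes the induction.

For $m=N$ we obtain $x'\in W(x)$ and $x\in W(x')$. Hence $E(x)=E(x')$ and $W(x)=W(x')$.
\end{proof}

\begin{corollary}[Lennard-Jones clusters]\label{cor:LJ}
Let $\varphi(r)=r^{-12}-2r^{-6}$ and $X=\R^3$. There is an absolute constant $K$ such that, for
all $N$ and $0<\delta\le1$, the energy $E$ has at most $(K/\delta)^{3N}$ $\delta$-wells up to
relabeling.
\end{corollary}

\begin{proof}
Assumption~\ref{as:long} holds with $p=8$ and $p'=14$. Wells are invariant under translations,
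and a $\delta$-deep configuration is a local minimizer. So it suffices to show that every local
minimizer $x$ has an admissible translate, for an absolute constant $A$.

Stationarity under dilations gives $\sum r_{ij}^{-12}=\sum r_{ij}^{-6}=-E(x)$. The
Lennard-Jones potential is stable, that is, $E\ge-KN$ \cite[Ch.~3]{Rue69}. Since
$r^{-7}\le r^{-6}+r^{-12}$, condition (ii) follows.

For (i) we use Earnshaw's argument. We have $\Delta\Phi=132r^{-14}-60r^{-8}<0$ for $r>2$.
Suppose that the particles split into two nonempty groups at distance greater than $2$. As a
function of a translation applied to one group, the energy then has a negative Laplacian at the
origin. This contradicts minimality. So the particles are joined by a tree with edges of length
at most $2$. Translate $x_1$ to the origin. The unit cubes meeting this tree form a connected
family of size $O(N)$, which gives (i).
\end{proof}

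\appendix
\section{Reminder on the results used}\label{sec:app}

A semi-algebraic set has finitely many connected components, and it is locally path connected.
We refer to \cite{BCR98} for these basic properties.

\begin{fact}[Perturbed constraint sets]\label{fact:bhp}
Let $g_1,\dots,g_m:\R^n\to\R$.
\begin{itemize}
\item[(i)] \cite[Cor.~3.7]{BHP18} If the $g_i$ are differentiable and semi-algebraic, then the
set of $\alpha\in\R$ for which MFCQ fails somewhere in $[g_1\le\alpha,\dots,g_m\le\alpha]$ is
finite.
\item[(ii)] \cite{SR79}, \cite[Th.~2.7]{BHP18} If the $g_i$ are $\mathcal C^\infty$, then for
almost every $\mu\in\R^m$ the active gradients are linearly independent at each point of
$[g_1\le\mu_1,\dots,g_m\le\mu_m]$.
\end{itemize}
\end{fact}

\begin{fact}[Counting components]\label{fact:MT}
Consider polynomials of degree at most $D$ on $\R^n$.
\begin{itemize}
\item[(i)] (Milnor--Thom, see \cite[Ch.~11]{BCR98}) Their common zero set has at most
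$D(2D-1)^{n-1}$ connected components.
\item[(ii)] \cite{BPR05} A set defined by a Boolean combination of sign conditions on $s$ of
them has at most $5^sD(2D-1)^{n-1}$ connected components.
\end{itemize}
\end{fact}

\begin{fact}[Sphere separators \cite{MTTV97}]\label{fact:sep}
Let $\theta=(d+1)/(d+2)$. From the contact graph of $n$ balls in $\R^d$, one can delete at most
$K(d)\,n^{1-1/d}$ vertices so that the others form two sets, each of size at most $\theta n$,
with no edge between them.
\end{fact}

\begin{fact}[Semi-algebraic neighborhoods, see {\cite{Dur83} and \cite[Ch.~9]{BCR98}}]
\label{fact:retract}
Let $g\ge0$ be a continuous semi-algebraic function on a compact semi-algebraic set. For all
small $t>0$, the sets $[g=0]$ and $[g\le t]$ are homotopy equivalent.
\end{fact}

\begin{fact}[Morse inequalities with constraints \cite{JJT00}]\label{fact:morse}
Let $D\subset\R^n$ be a compact set defined by finitely many smooth inequalities, whose active
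gradients are everywhere independent. Consider a smooth function whose KKT points on $D$ are
all nondegenerate. This means that the active multipliers are nonzero and that the Hessian of
the Lagrangian is nondegenerate on the tangent space of the active constraints. Then the sum of
the Betti numbers of $D$ is at most the number of KKT points.
\end{fact}

\end{document}
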